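\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\les}{\lesssim}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\let\Re\relax\DeclareMathOperator{\Re}{Re}
\let\Im\relax\DeclareMathOperator{\Im}{Im}

\begin{document}

\title[Infinite-volume Gibbs measures for focusing NLS]
{Infinite-volume Gibbs measures for the focusing cubic Schr\"odinger equation}
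\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
With the mass cutoff of Lebowitz, Rose and Speer (1988), the Gibbs measure of the focusing cubic Schr\"odinger equation collapses to a point mass in the large torus limit. The non-trivial limits found by Tolomeo and Weber (2023) require a nonlinearity that vanishes as the volume grows. We show that the collapse disappears if the cutoff is placed on the mass of each soliton, that is, if the Lax spectrum is confined to a strip. For every fixed strength of the nonlinearity, every infinite-volume limit point is then a translation-invariant, locally Brownian, non-Gaussian measure. For almost every initial datum the focusing equation on the line has a unique global solution, and the flow preserves the measure.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about thermal equilibrium in infinite volume for the focusing cubic nonlinear Schr\"odinger equation (NLS)
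\begin{equation}\label{NLS}
iu_t+u_{xx}+2\beta|u|^2u=0,\qquad \beta>0,
\end{equation}
whose Hamiltonian and mass are
\[
H(u)=\int|u_x|^2-\beta\int|u|^4,\qquad M(u)=\int|u|^2 .
\]
Fix $\alpha>0$. On the torus $L\T=\R/L\Z$, $L\ge1$, the quadratic part of $e^{-H-\alpha M}du$ is the law $\mu_L$ of
\[
u(x)=\sum_{k\in\frac{2\pi}{L}\Z}\frac{g_k}{\sqrt{\alpha+k^2}}\,\frac{e^{ikx}}{\sqrt L},
\]
where the $g_k$ are independent standard complex Gaussians, $\E|g_k|^2=1$. We regard functions on $L\T$ as periodic functions on $\R$, so that $\mu_L$ converges to the Ornstein-Uhlenbeck measure $\mu_{OU}$ on $C(\R)$.

The remaining factor $\exp(\beta\int|u|^4)$ is not integrable, and has to be restricted to a conserved set. Lebowitz, Rose and Speer \cite{LRS} used a mass cutoff, which on a large torus takes the form $M(u)\le\NN L$. This gives an invariant measure for each $L$ \cite{Bo94}, but no thermodynamic limit. Almost all of the mass gathers in one soliton, the logarithm of the partition function grows like $L^3$, and the measure tends to $\delta_{u=0}$ \cite{Ri,TW}.

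We use a conserved cutoff which limits the size of each soliton and leaves their number free. Consider the Zakharov-Shabat system \cite{ZS}
\begin{equation}\label{ZS}
\psi_x=U\psi,\qquad U=-iz\sigma_3+Q,\qquad
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
Q=\begin{pmatrix}0&u\\-\bar u&0\end{pmatrix},
\end{equation}
and its fundamental matrix $\MM_u(x;z)$, with $\MM_u(0;z)=I$. For $u\in L^2(L\T)$ set
\[
D_u(z)=\tr\MM_u(L;z),\qquad h(u)=\sup\{\Im z: D_u(z)\in[-2,2]\}.
\]
Thus $h(u)$ is the height of the Lax spectrum, and $h(\sqrt\beta u)$ is conserved by \eqref{NLS}. On the line, an eigenvalue $z$ corresponds to a soliton of mass $4\Im z/\beta$. The main result of the paper reads as follows.

\begin{theorem}\label{thm:main}
Let $\alpha,\beta,\kappa>0$ and $0<\NN\le\infty$, and consider the probability measure
\begin{equation}\label{Gibbs}
d\rho_L=\frac1{Z_L}\exp\Big(\beta\int_{L\T}|u|^4\Big)\,
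\1_{\{h(\sqrt\beta u)\le\kappa\}}\,\1_{\{M(u)\le\NN L\}}\,d\mu_L .
\end{equation}
\begin{itemize}
\item[(i)] \textup{(stability)} We have $0<Z_L<\infty$. As $L\to\infty$, $\log Z_L=O(L)$ and the measures $\rho_L$ are tight on $C(\R)$.
\end{itemize}
Every weak limit point $\rho$ of $\rho_L$ as $L\to\infty$ has the following properties.
\begin{itemize}
\item[(ii)] \textup{(no collapse)} It is invariant under translations and phase rotations, and $\E_\rho|u(0)|^4<\infty$. On compact intervals $I$, its relative entropy satisfies
\[
\Ent\big(\rho|_I\,\big|\,\mu_{OU}|_I\big)\le C(1+|I|).
\]
In particular $\rho|_I$ is absolutely continuous with respect to $\mu_{OU}|_I$.
\item[(iii)] \textup{(invariance)} There is a Borel set $\Sigma\subset L^2_\loc(\R)$ with $\rho(\Sigma)=1$, each element of which is the initial datum of exactly one global tempered solution of \eqref{NLS} on the line. The solution maps form a group of Borel bijections of $\Sigma$ preserving $\rho$. Along any sequence with $\rho_L\to\rho$, the periodic solutions converge in law to this solution.
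\item[(iv)] \textup{(interaction)} The measure $\rho$ is not Gaussian, nor a mixture of translation- and phase-invariant Gaussian measures. No random weak solution of \eqref{NLS} with another coupling $\beta'\in\R\setminus\{\beta\}$ has law $\rho$ at all times.
\end{itemize}
\end{theorem}

Weak and tempered solutions are defined in Subsection \ref{ss:dyn}. No parameter has to be small, and none depends on $L$. For $\NN<\infty$, $\rho_L$ is the measure of \cite{LRS} conditioned on a conserved event. The case $\NN=\infty$ shows that the mass cutoff can then be dropped.

The infinite-volume problem for \eqref{NLS} was taken up by McKean \cite{McK}, and Rider \cite{Ri} proved that the limit at fixed mass density is trivial. Seong and Sosoe \cite{SS} described the fluctuations around the collapsing soliton. Tolomeo and Weber \cite{TW} let the coupling depend on $L$ and found a phase transition, which in the cubic case occurs for $\beta=\beta_0/L$. For small $\beta_0$ and large enough $\NN$ their limit is $\mu_{OU}$, an invariant measure of the linear equation. Their scaling is what suggests \eqref{Gibbs}. By Lemma \ref{lem:floquet}, if $\beta=\beta_0/L$ then the mass cutoff by itself forces $h(\sqrt\beta u)\le\max(1,16\beta_0\NN)$. Theorem \ref{thm:main} says that this bound on the spectrum is enough for stability, even when the coupling stays fixed.

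On the line, invariance of Gibbs measures is known for the defocusing cubic NLS (Bourgain \cite{Bo00}), the defocusing quintic NLS (Bringmann and Staffilani \cite{BS}) and the defocusing mKdV equation (Forlano, Killip and Vi\c san \cite{FKV}). See also \cite{KMV} for white noise and KdV. Infinite systems of focusing solitons are studied in the theory of soliton gases \cite{ET} and in generalised hydrodynamics \cite{KCB}. To our knowledge, Theorem \ref{thm:main} is the first non-trivial infinite-volume limit of Gibbs measures for a focusing NLS at fixed coupling. We do not prove that the limit point is unique. The method uses integrability, and does not apply to other powers.

\subsection{Construction of the measure and the fourth moment bound}

The usual way to bound a focusing partition function is to dominate the potential energy by the kinetic energy on the cutoff set. This fails for \eqref{Gibbs}. Take $\beta=1$. A soliton of order $N$ with eigenvalue $i\kappa$ has mass $4N\kappa$ and negative energy, and it can reach the amplitude $2N\kappa$ (see \cite{BB}). At that moment
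\[
\int|u|^4>\int|u_x|^2\ge \|u\|_{L^\infty}^4/M(u)=4N^3\kappa^3.
\]
Such peaks are short-lived, however. The main new estimate of the paper controls the potential energy \emph{on average over the dynamics}. We write $\fint=\frac1L\int_0^L dx$ and $m=m(u)=\fint|u|^2$.

\begin{theorem}[Fourth moment bound]\label{thm:L4}
Let $\beta=1$. Let $\nu$ be a probability measure on $L^2(L\T)$ which is invariant under \eqref{NLS}, with $\E_\nu\fint|u|^4<\infty$ and $h(u)\le\kappa$ almost surely. Then
\[
\E_\nu\fint|u|^4\le\E_\nu\big[2m^2+8\kappa^2m\big].
\]
\end{theorem}

The term $2m^2$ is the value for a Gaussian field. The second term has the order of the soliton contribution, since a soliton with eigenvalue $i\kappa$ has $\int|u|^4=\frac83\kappa^2M(u)$. For $\NN<\infty$ we know in advance that $\rho_L$ is invariant, so the upper bound on $Z_L$ follows from
\[
\log Z_L=\beta\,\E_{\rho_L}\int_{L\T}|u|^4-\Ent(\rho_L|\mu_L).
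\]
In other words, invariance is used here to estimate the measure.

To prove Theorem \ref{thm:L4}, we consider the growth rates $\gamma(z)$ in space and $v(z)$ in time of a Floquet solution of \eqref{ZS}. Both are harmonic, and are defined up to a common sign. Hence $v\nabla\gamma-\gamma\nabla v$ is a single-valued, divergence-free vector field. We compute a weighted flux of this field through a horizontal line twice, from above and from below. For finite-gap solutions, $\gamma$ and $v$ are the imaginary parts of the quasi-momentum and the quasi-energy. It is classical that these generate the averaged densities and currents \cite{FFM,ToWa}. Bertola and Tovbis \cite{BT} expressed the mean of $|u|^2$ as a Dirichlet energy. What we add is an upper bound for the mean of $|u|^4$ which holds at infinite kinetic energy.

\subsection{Dynamics on the line}\label{ss:dyn}

A \emph{weak solution} of \eqref{NLS} is a distributional solution $u\in L^3_\loc(\R^2)$ such that $t\mapsto u(t)$ is weakly continuous from $\R$ to $L^2_\loc(\R)$. The quantity
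\[
N_T(x)=\sup_{|t|\le T}\int_x^{x+1}|u(t,y)|^2dy
\]
is then locally bounded. We call $u$ \emph{tempered} if $N_T(x)\le C_T(1+|x|)$ for every $T$.

We obtain solutions by compactness, as in \cite{CdS}. The Gronwall argument by which \cite{Bo00,BS} compare two solutions needs $|u|^2\les\log|x|$ for large $x$, which is much more than we know about $\rho$. We replace it with the following.

\begin{theorem}[Uniqueness]\label{thm:uniq}
Two tempered solutions of \eqref{NLS} with the same initial datum coincide.
\end{theorem}

The proof compares the fundamental solutions of the two Lax pairs and ends with Liouville's theorem, as uniqueness proofs for Riemann-Hilbert problems do (see for instance \cite{BM}). The Lax operator was used by Chapouto, Killip and Vi\c san \cite{CKV} to prove uniqueness of bounded solutions of KdV, and by Klaus \cite{Kl} to solve the defocusing NLS for a class of bounded data.

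\subsection{The weakly nonlinear case}

The two regimes found in \cite{TW} reappear when we first let $L\to\infty$ and then $\beta\to0$, with $\kappa$ in the role of $\beta_0$.

\begin{theorem}[Weak nonlinearity]\label{thm:weak}
Fix $\alpha,\kappa>0$ and let $\NN=\infty$. For each $\beta$, let $\rho^\beta$ be a limit point of \eqref{Gibbs}.
\begin{itemize}
\item[(i)] There is $\kappa_0(\alpha)>0$ such that if $\kappa\le\kappa_0$, then $\rho^\beta|_I\to\mu_{OU}|_I$ in total variation as $\beta\to0$, for every compact interval $I$.
\item[(ii)] If $\kappa>\sqrt\alpha$, there is $c>0$ such that $\rho^\beta(|u(0)|\ge c\beta^{-1/2})\ge c$ for all small $\beta$.
\end{itemize}
\end{theorem}

In case (ii) the field has the amplitude of a soliton on a positive fraction of the line. The thresholds are not meant to be sharp.

\subsection{Structure of the paper}

Section \ref{s:prelim} sets up the Lax pair for weak solutions and the Floquet theory that we need. Theorem \ref{thm:L4} is proved in Section \ref{s:L4}. Section \ref{s:constr} contains the proof of Theorem \ref{thm:main} (i) and (ii). In Section \ref{s:dyn} we prove Theorem \ref{thm:uniq} and Theorem \ref{thm:main} (iii) and (iv), and in Section \ref{s:weak} we prove Theorem \ref{thm:weak}. Appendix \ref{a:BD} derives a local entropy inequality from the Bou\'e-Dupuis formula, and Appendix \ref{a:G} collects Gaussian estimates.

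\section{Preliminaries}\label{s:prelim}

We write $z=\xi+i\eta$ and $\Gamma=\{z:\eta\ge|z|/2\}$. We denote by $P_{\le K}$ and $P_{>K}$ the Fourier projections on $|k|\le K$ and $|k|>K$. We use the variational formula $\Ent(\nu|\mu)=\sup_F(\E_\nu F-\log\E_\mu e^F)$, in which $F$ may range over bounded continuous functions, or over Borel functions bounded below with $\E_\mu e^F<\infty$. The following are the only facts about periodic NLS that we quote.

\begin{proposition}[\cite{Bo93,LRS,Bo94}]\label{prop:B}
Equation \eqref{NLS} defines a continuous global flow on $L^2(L\T)$ which conserves $M$ and whose trajectories lie in $L^4_\loc(\R^2)$. For all $\beta,B>0$, the measure $\exp(\beta\int|u|^4)\1_{\{M\le B\}}\mu_L$ is finite and invariant under this flow.
\end{proposition}

If $u$ solves \eqref{NLS}, then $\sqrt\beta u$ solves it with $\beta=1$. We therefore take $\beta=1$ in this section, in Section \ref{s:L4} and in Subsection \ref{ss:uniq}.

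For a non-zero solution $\psi$ of \eqref{ZS}, set
\[
n=\frac{|\psi_1|^2-|\psi_2|^2}{|\psi|^2},\qquad s=\frac{\bar\psi_1\psi_2}{|\psi|^2},\qquad\text{so that}\quad n^2+4|s|^2=1 .
\]
Direct computation gives
\begin{equation}\label{bloch}
\partial_x\log|\psi|=\eta n,\qquad s_x=2i\xi s-n(\bar u+2\eta s).
\end{equation}

\subsection{The Lax pair for weak solutions}

Let $V=2zU+i|u|^2\sigma_3+i\sigma_3Q_x$. For smooth $u$,
\begin{equation}\label{curv}
U_t-V_x+[U,V]=\begin{pmatrix}0&f\\-\bar f&0\end{pmatrix},\qquad f=u_t-iu_{xx}-2i|u|^2u.
\end{equation}
Since $i\sigma_3QU=-zQ-i|u|^2\sigma_3$, for solutions of \eqref{ZS} the equation $\psi_t=V\psi$ can be written as
\begin{equation}\label{time}
\psi_t=(i\sigma_3Q\psi)_x+\big(-2iz^2\sigma_3+3zQ+2i|u|^2\sigma_3\big)\psi .
\end{equation}
A \emph{Lax solution} is a continuous $\psi:\R^2\to\C^2$ which satisfies \eqref{ZS} for every $t$ and \eqref{time} in distributions.

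\begin{lemma}\label{lem:lax}
Let $u$ be a weak solution.
\begin{itemize}
\item[(i)] There is an absolute constant $C$ such that every Lax solution satisfies, for $|t|,|t'|\le T$,
\[
|\psi(t,x)|\le C\exp\big(C|t-t'|(1+|z|+N_T(x))^2\big)|\psi(t',x)| .
\]
\item[(ii)] There is a continuous matrix function $\Psi(t,x;z)$, entire in $z$, whose columns are Lax solutions, with $\Psi(0,0;z)=I$, $\det\Psi=1$ and $\Psi(t,x;\bar z)^*=\Psi(t,x;z)^{-1}$. If $u$ is $L$-periodic, then $\Psi(t,x+L)=\Psi(t,x)\Psi(0,L)$, and $D_u$ and $h(u)$ are conserved.
\item[(iii)] A non-zero Lax solution satisfies, in distributions,
\begin{equation}\label{dtlog}
\partial_t\log|\psi|=4\xi\eta\,n-4\eta\Im(us).
\end{equation}
On a rectangle where $\psi_1\ne0$, with $\varrho=\psi_2/\psi_1$,
\begin{equation}\label{dtlog1}
\partial_t\log\psi_1=-2iz^2+(iu\varrho)_x+2i|u|^2+4zu\varrho+iu^2\varrho^2 .
\end{equation}
\end{itemize}
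\end{lemma}

\begin{proof}
(i) Let $\ell=\frac1{100}(1+|z|+N_T(x))^{-1}$. Then $\int_x^{x+\ell}\|U\|\le\frac15$, so $|\psi(t,y)-\psi(t,x)|\le\frac12|\psi(t,x)|$ for $y\in[x,x+\ell]$. Take a smooth $\chi\ge0$ supported in this interval, with $\int\chi=1$, $\chi\les\ell^{-1}$ and $|\chi'|\les\ell^{-2}$. The vector $b(t)=\int\chi\psi\,dy$ has length comparable to $|\psi(t,x)|$, and \eqref{time} gives $|b'|\les\ell^{-2}|b|$. Gronwall's inequality concludes the argument. If a term $\mathcal E\psi$ is added to \eqref{time}, the same proof gives an extra factor $\exp(C\|\mathcal E\|_{L^1_tL^\infty_x})$.

(ii) Let $u_\eps$ be a space-time mollification of $u$. The associated matrix \eqref{curv}, which we call $E_\eps$, tends to $0$ in $L^1_\loc(\R^2)$, because $u\in L^3_\loc$. Write $\MM_\eps=\MM_{u_\eps(t)}(x;z)$. By the Arzel\`a-Ascoli theorem, the fundamental matrix is sequentially continuous under weak $L^2_\loc$ convergence of the potential. Since $u_\eps(t_\eps)\rightharpoonup u(t)$ whenever $t_\eps\to t$, we get $\MM_\eps\to\MM_{u(t)}(x;z)$ locally uniformly in $(t,x,z)$.

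Define $\Psi_\eps$ by solving $\partial_t\Psi_\eps=V_\eps\Psi_\eps$ on $x=0$ with $\Psi_\eps(0,0)=I$, and setting $\Psi_\eps(t,x)=\MM_\eps\Psi_\eps(t,0)$. The matrix $Y=\partial_t\Psi_\eps-V_\eps\Psi_\eps$ vanishes at $x=0$ and solves $Y_x=U_\eps Y+E_\eps\Psi_\eps$. Hence $Y=\mathcal E_\eps\Psi_\eps$, where
\[
\mathcal E_\eps=\MM_\eps\Big(\int_0^x\MM_\eps^{-1}E_\eps\MM_\eps\,dy\Big)\MM_\eps^{-1}\longrightarrow0
\]
locally in $L^1_tL^\infty_x$, uniformly for bounded $z$.

Restrict $t$ and $z$ to bounded sets and take $\chi$ as in (i) at $x=0$. By the proof of (i), the matrices $\int\chi\Psi_\eps\,dx=(\int\chi\MM_\eps\,dx)\Psi_\eps(t,0)$ are bounded and equicontinuous in $t$. They are holomorphic in $z$, and $\|\int\chi\MM_\eps\,dx-I\|\le\frac12$. So a subsequence of $\Psi_\eps$ converges locally uniformly, and the limit $\Psi$ satisfies \eqref{ZS} and \eqref{time}. The identities for $\det\Psi$ and $\Psi^*$ are inherited from $\Psi_\eps$, since $U$ and $V$ are traceless, $U(\bar z)^*=-U(z)$ and $V(\bar z)^*=-V(z)$.

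By (i), a Lax solution is determined by its value at $(0,0)$. This gives the identity in the periodic case. It shows that $\MM_{u(t)}(L)=\Psi(t,L)\Psi(t,0)^{-1}$ is conjugate to $\Psi(0,L)$.

(iii) Locally $\psi\in L^\infty_tH^1_x$ and $\psi_t\in L^\infty_tH^{-1}_x$, so the chain rule is justified by mollifying in $x$. Pair \eqref{time} with $\chi\psi/|\psi|^2$, where $\chi$ is a real test function, and take the real part. Since $i\sigma_3Q$ is anti-Hermitian, the term in which $\partial_x$ falls on $\chi/|\psi|^2$ drops out. Using the formula for $i\sigma_3QU$, we are left with
\[
\partial_t\log|\psi|=|\psi|^{-2}\Re\,\psi^*\big(-2iz^2\sigma_3+2zQ+i|u|^2\sigma_3\big)\psi .
\]
This is \eqref{dtlog}, because $\psi^*Q\psi=2i\Im(us)|\psi|^2$. For \eqref{dtlog1}, divide the first component of \eqref{time} by $\psi_1$ and use $\partial_x\log\psi_1=-iz+u\varrho$.
\end{proof}

\subsection{Large spectral parameter}

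Let $G_z(x)=e^{2izx}\1_{\{x>0\}}$. We have $\|G_z\|_{L^1}=1/(2\eta)$, and $-2izG_z$ is an approximate identity as $z\to\infty$ in $\Gamma$.

\begin{lemma}\label{lem:ric}
Suppose that $\sup_x\int_x^{x+1}|u|^2\le N$ and $\eta\ge\max(1,16N)$. Then the equation
\begin{equation}\label{ric}
r=-G_z*(\bar u+ur^2)
\end{equation}
has a unique solution with $\|r\|_{L^\infty}\le1$. It is holomorphic in $z$, it satisfies
\begin{equation}\label{rbound}
|r|\le2|G_z|*|u|\le2(N/\eta)^{1/2}\le\tfrac12,
\end{equation}
and $\phi=\exp\big(\int_0^x(-iz+ur)\big)(1,r)$ solves \eqref{ZS}.
\end{lemma}

\begin{proof}
Cauchy-Schwarz on unit intervals gives $|G_z|*|u|\le(N/\eta)^{1/2}\le\frac14$. So the right-hand side of \eqref{ric} is a contraction of the unit ball of $L^\infty$. The fixed point solves $r_x=2izr-\bar u-ur^2$, which is the Riccati equation of \eqref{ZS}.
\end{proof}

If $u\in L^p(L\T)$ with $2\le p<\infty$, we can take $N=M(u)$. Then $r$ is periodic, and
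\begin{equation}\label{rlim}
\|r\|_{L^p}\le\eta^{-1}\|u\|_{L^p},\qquad 2izr\to\bar u\ \text{ in }L^p(L\T)\text{ as }z\to\infty\text{ in }\Gamma .
\end{equation}

\subsection{Floquet theory}

Let $u\in L^2(L\T)$. A Floquet solution is a non-zero solution of \eqref{ZS} with $\psi(x+L)=\lambda\psi(x)$. The multipliers $\lambda$ are the roots of $\lambda+\lambda^{-1}=D_u(z)$. For $\eta\ge0$ put
\[
\gamma_u=L^{-1}\big|\log|\lambda|\big|,\qquad d=\eta-\gamma_u,\qquad\omega=\omega_u=\eta^2-\gamma_u^2 .
\]
The function $\gamma_u$ is continuous, vanishes exactly where $D_u\in[-2,2]$, and is harmonic elsewhere. It is therefore subharmonic. By \eqref{bloch} and Jensen's inequality, every Floquet solution satisfies
\begin{equation}\label{floq}
L^{-1}\log|\lambda|=\eta\fint n,\qquad 4\eta^2\fint|s|^2\le\omega .
\end{equation}
In particular $0\le d\le\eta$ and $\eta d\le\omega\le2\eta d$. The set $\{h\le\kappa\}$ is invariant under translations and phase rotations, and it is closed in $L^2$ by Hurwitz's theorem.

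\begin{lemma}\label{lem:floquet}
We have $h(u)\le\|u\|_{L^\infty}$ and $h(u)\le\max(1,16M(u))$. If $h(u)\le\kappa$, then the following hold.
\begin{itemize}
\item[(i)] In $\{\eta>\kappa\}$ we have $d\le\kappa$, and $d$ is the Poisson integral of a positive measure of mass $\frac\pi2m$ on the line $\{\eta=\kappa\}$. The conjugate Poisson integral $\tilde d$ equals $-\Im\fint ur$ for $\eta>\max(\kappa,1,16M(u))$.
\item[(ii)] For every $\eta>0$, $\int_\R d(\xi+i\eta)\,d\xi\le\frac\pi2m$.
\item[(iii)] For every $K>\kappa$,
\[
\fint|P_{\le K}u|^2\le9K\kappa+6\Big(\frac\kappa K\Big)^{1/2}\Big(\fint|u|^4\Big)^{1/2}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
If $|\lambda|=1$, pair $z\psi=i\sigma_3\psi_x-i\sigma_3Q\psi$ with $\psi$ over a period. The first term on the right gives a real number, so $|\eta|\le\|u\|_{L^\infty}$. If $\eta\ge\max(1,16M(u))$, then $\phi$ from Lemma \ref{lem:ric} is a Floquet solution with
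\[
L^{-1}\log|\lambda|=\eta+\Re\fint ur\ge\eta-m/\eta>0 .
\]
This gives the second bound on $h$. It also gives $d=-\Re\fint ur$, so $\eta\,d(i\eta)\to m/2$ by \eqref{rlim}.

(i) The functions $\gamma_u$ and $d$ are non-negative and harmonic in $\{\eta>\kappa\}$, and we have just found their behaviour at $i\infty$. Their Herglotz representations give $\gamma_u\ge\eta-\kappa$ and the formula for $d$. The holomorphic functions $\tilde d-id$ and $i\fint ur$ have the same imaginary part and vanish at $i\infty$, so they are equal.

(ii) Since $d$ is continuous, non-negative and superharmonic, it dominates the Poisson integral of its restriction to any horizontal line. Evaluate this inequality at $iy$, multiply by $y$ and let $y\to\infty$.

(iii) Take $z=iK$ and $|\lambda|>1$. Then $\fint(1-n)=d/K\le\kappa/K$. Hence $\fint|s|^2\le\kappa/(2K)$ and $\fint(1-n)^4\le8\kappa/K$. By \eqref{bloch}, $\bar u=-s_x-2Kns+(1-n)\bar u$. Therefore
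\[
\fint|P_{\le K}u|^2\le18K^2\fint|s|^2+2\fint(1-n)^2|u|^2,
\]
and Cauchy-Schwarz finishes the proof.
\end{proof}

\section{The fourth moment of an invariant measure}\label{s:L4}

Under the hypotheses of Theorem \ref{thm:L4}, we prove the stronger inequality
\begin{equation}\label{L4}
\E_\nu\Big[\fint|u|^4+\frac{16}\pi\int_0^\kappa\!\!\int_\R\omega_u\,d\xi\,d\eta\Big]\le\E_\nu\big[2m^2+8\kappa^2m\big].
\end{equation}
The map $u\mapsto(D_u,m(u))$ is continuous with values in a Polish space, and it is conserved. Disintegrate $\nu$ along it. Almost every conditional measure is invariant at rational times, hence at all times. So we may assume that $D_u=D$ and $m$ are deterministic, and then so are $d$, $\tilde d$ and $\omega$. We write $\langle\,\cdot\,\rangle=\E_\nu\fint$ and $A=\langle|u|^4\rangle$.

The set $\mathcal Z=\{D^2=4\}$ is discrete, as $D$ is entire and not constant. On a disc $B\subset\C\setminus\mathcal Z$ choose a holomorphic multiplier $\lambda(z)$. It is a simple eigenvalue of $\MM_u(L;z)$, so it determines $n$ and $s$ as continuous functions of $(u,x,z)$. Define
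\[
\gamma=L^{-1}\log|\lambda|,\qquad w=-4\eta\langle\Im(us)\rangle,\qquad v=4\xi\gamma+w .
\]
These functions are bounded for bounded $z$ and vanish on the real axis. For $\eta\ge0$, \eqref{floq} gives
\begin{equation}\label{wbound}
w^2\le4m\omega\le8m\eta d .
\end{equation}
The next lemma is the only place where invariance of $\nu$ is used.

\begin{lemma}\label{lem:harm}
The functions $\gamma$ and $v$ are harmonic in $B$. They both change sign when $\lambda$ is replaced by $\lambda^{-1}$.
\end{lemma}

\begin{proof}
Both claims are clear for $\gamma$. For $v$ we use the following fact: if two real random variables have the same law and their difference is bounded, then the difference has mean zero. (Truncate both to $[-R,R]$ and let $R\to\infty$.)

For each $u$, choose a Floquet solution $\psi$ with multiplier $\lambda$ which is holomorphic and non-zero on $B$. For its value at $x=0$ one can take a non-trivial column of $\MM_u(L)-\lambda^{-1}$, divided by a holomorphic function with the same zeros. Given $\ph\in C_c^\infty(B)$, let
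\[
F(u)=\int_B\Delta\ph(z)\fint\log|\psi(x;z)|\;d\xi\,d\eta .
\]
The function $\Delta_z\log|\psi|$ depends only on the line $\C\psi$ and its $z$-derivative. So $F$ is independent of the choice of $\psi$, and continuous in $u$. By Lemma \ref{lem:lax} (ii), $\Psi(t,x;z)\psi(0;z)$ is an admissible choice for $u(t)$. Hence \eqref{dtlog} and \eqref{floq} give
\[
F(u(1))-F(u(0))=\int_0^1\!\!\int_B\Delta\ph\,\Big(4\xi\gamma-4\eta\fint\Im(us)\Big)\,d\xi\,d\eta\,dt .
\]
The right-hand side is bounded, since $m$ is fixed. Taking expectations, $\int v\Delta\ph=0$. Thus $v$ is harmonic.

Now fix $z$, let $\psi^\pm$ have multipliers $\lambda^{\pm1}$, and let $v^\pm$ be the corresponding values of $v$. The determinant of two Lax solutions is constant. The same argument applied to
\[
F(u)=\fint\log\frac{|\psi^+||\psi^-|}{|\det(\psi^+,\psi^-)|}
\]
therefore gives $v^++v^-=0$.
\end{proof}

It follows that quadratic expressions in $\gamma$, $v$, $w$ and their derivatives are single-valued and smooth on $\C\setminus\mathcal Z$. Moreover
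\begin{equation}\label{J}
\Delta w=-8\gamma_\xi,\qquad\operatorname{div}J=0\quad\text{for}\quad J=(J_1,J_2)=v\nabla\gamma-\gamma\nabla v .
\end{equation}
Near $z_0\in\mathcal Z$, $\gamma$ and $v$ are bounded harmonic functions of $\sqrt{z-z_0}$ on a punctured disc. They extend across the puncture, so their gradients in $z$ are $O(|z-z_0|^{-1/2})$. Hence small circles around $\mathcal Z$ contribute nothing to the integrations by parts below.

\subsection{Above the spectrum}

In $\{\eta>\kappa\}$ we take the branch with $\gamma=\eta-d>0$, and set $W=w-4\eta\tilde d$.

\begin{lemma}\label{lem:W}
For every $Y>\kappa$, the function $W$ is square integrable on $\{\eta=Y\}$, and above this line it is the Poisson integral of its values there. As $z\to\infty$ in $\Gamma$,
\[
W(z)=-\frac{A\,\xi\eta}{2|z|^4}+o(|z|^{-2}).
\]
\end{lemma}

\begin{proof}
Since $\tilde d_\eta=d_\xi$, we have $\Delta(4\eta\tilde d)=8d_\xi=\Delta w$, so $W$ is harmonic. By Lemma \ref{lem:floquet} (i), $d$ and $|\tilde d|$ are at most $m/(2(\eta-\kappa))$, and on horizontal lines $d\in L^1\cap L^2$ and $\tilde d\in L^2$. Together with \eqref{wbound}, this shows that $W$ is bounded on $\{\eta\ge Y\}$ and square integrable on its boundary. The first claim follows.

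For large $\eta$ we have $s=r/(1+|r|^2)$ and $\tilde d=-\langle\Im(ur)\rangle$, so
\[
W=4\eta\Big\langle\Im(ur)\frac{|r|^2}{1+|r|^2}\Big\rangle .
\]
Now use \eqref{rbound}, \eqref{rlim} with $p=4$, and dominated convergence.
\end{proof}

Fix $Y>\kappa$, write $\int_Y$ for the integral in $\xi$ over $\{\eta=Y\}$, and let
\[
f_R(\xi)=\xi\,(1+\xi^2/R^2)^{-2}.
\]

\begin{lemma}\label{lem:above}
We have
\[
\lim_{R\to\infty}\int_Yf_RJ_2=-\frac\pi4A+2\pi mY^2+\frac\pi2m^2-\int_Yw\tilde d .
\]
\end{lemma}

\begin{proof}
Let $\Lambda=|\partial_\xi|$. On Poisson integrals $\partial_\eta=-\Lambda$. Applying Lemma \ref{lem:W} on a lower line, we see that $W,w,d,\tilde d$ lie in every $H^k(\R)$ on $\{\eta=Y\}$, and that
\begin{equation}\label{weta}
w_\eta=-\Lambda w+4\tilde d .
\end{equation}
Since $J_2=w\gamma_\eta-\gamma w_\eta=(w-Yw_\eta)+(dw_\eta-wd_\eta)$, we obtain
\[
J_2=(W-YW_\eta)-4Y^2d_\xi+4d\tilde d+(w\Lambda d-d\Lambda w).
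\]
We treat the four terms in order.

If $p_R$ is the Poisson kernel at height $R$, then $f_R=-\frac\pi2R^3p_R'$. By Lemma \ref{lem:W} and interior estimates for harmonic functions,
\[
\int_Yf_R(W-YW_\eta)=\frac\pi2R^3(W_\xi-YW_{\xi\eta})\big(i(Y+R)\big)\to-\frac\pi4A .
\]
Next, $f_R'\to1$ boundedly. Hence $-4Y^2\int_Yf_Rd_\xi\to4Y^2\int_Yd=2\pi mY^2$. Since $\tilde d$ is the Hilbert transform of $d$,
\[
4\int_Yf_R\,d\,\tilde d=\frac2\pi\iint\frac{f_R(\xi)-f_R(\xi')}{\xi-\xi'}\,d(\xi+iY)\,d(\xi'+iY)\,d\xi\,d\xi'\to\frac\pi2m^2 .
\]
The last term gives $\int_Yw\,[f_R,\Lambda]d$. The Fourier transform of $[f_R,\Lambda]d$ at $k$ is
\[
\frac1{2\pi}\int\widehat{f_R'}(l)\,\frac{|k-l|-|k|}{il}\,\hat d(k-l)\,dl .
\]
Here $\frac1{2\pi}\widehat{f_R'}$ is an approximate identity. The quotient is bounded by $1$, and equals $i\operatorname{sgn}k$ for $|l|<|k|$. So $[f_R,\Lambda]d\to-\tilde d$ in $L^2$.
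\end{proof}

\subsection{Inside the strip}

Let $\Omega=\{0<\eta<Y\}$. By Lemma \ref{lem:floquet} (ii) and \eqref{wbound}, $\omega$ and $w^2$ are integrable on $\Omega$.

\begin{lemma}\label{lem:below}
We have
\[
\lim_{R\to\infty}\int_Yf_RJ_2\ge4\int_\Omega\omega-\int_Yw\tilde d .
\]
\end{lemma}

\begin{proof}
Let $\chi_R=\chi(\xi/R)$, where $\chi\in C_c^\infty(\R)$, $0\le\chi\le1$ and $\chi(0)=1$. There are no boundary terms on the real axis in what follows, because $\gamma$, $w$, $d$ and $\omega_\eta$ vanish there.

We first check that $\gamma_\xi^2$ is integrable on $\Omega$. The function $d=\eta-|\gamma|$ is locally Lipschitz off $\mathcal Z$, and $\Delta\omega=2-2|\nabla\gamma|^2$. So, almost everywhere,
\[
\gamma_\xi^2\le|\nabla d|^2=2d_\eta-\tfrac12\Delta\omega,
\]
and therefore
\[
\int_\Omega\chi_R\gamma_\xi^2\le\int_Y\chi_R\big(2d-\tfrac12\omega_\eta\big)-\frac12\int_\Omega\chi_R''\,\omega .
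\]
This is bounded in $R$, since $\omega=2\eta d-d^2$ and $|d_\eta|\le d/(Y-\kappa)$ on $\{\eta=Y\}$. In particular $w\gamma_\xi\in L^1(\Omega)$.

Next, $J_1=2w\gamma_\xi-(w\gamma)_\xi+4\omega-4\eta^2$. Testing $\operatorname{div}J=0$ against $f(\xi)$, with $f\in C_c^\infty(\R)$, gives
\[
\int_YfJ_2=\int_\Omega f'J_1=\int_\Omega f'\,(2w\gamma_\xi+4\omega)+\int_\Omega f''w\gamma .
\]
Since $J_2$ is bounded on $\{\eta=Y\}$, the equality of the outer terms extends to $f=f_R$ by approximation. As $|\gamma|\le Y$ and $\|f_R''\|_{L^2}\to0$, we get
\begin{equation}\label{flux}
\lim_{R\to\infty}\int_Yf_RJ_2=\int_\Omega(2w\gamma_\xi+4\omega).
\end{equation}

Finally, \eqref{J} gives $8w\gamma_\xi=|\nabla w|^2-\frac12\Delta(w^2)\ge-\frac12\Delta(w^2)$. We integrate against $\chi_R$, let $R\to\infty$ and use \eqref{weta}:
\[
8\int_\Omega w\gamma_\xi\ge-\int_Yww_\eta=\int_Yw\Lambda w-4\int_Yw\tilde d\ge-4\int_Yw\tilde d .
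\]
Inserting this in \eqref{flux} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:L4}]
Lemmas \ref{lem:above} and \ref{lem:below} give $A+\frac{16}\pi\int_\Omega\omega\le2m^2+8Y^2m$. Letting $Y\downarrow\kappa$, we obtain \eqref{L4}.
\end{proof}

\section{Construction of the measure}\label{s:constr}

We return to general $\beta$. For a bounded interval $\mathcal I$, let
\[
Z_L(\mathcal I)=\E_{\mu_L}\Big[\exp\Big(\beta\int_{L\T}|u|^4\Big)\1_{\{h(\sqrt\beta u)\le\kappa\}}\1_{\{m\in\mathcal I\}}\Big].
\]
If this is not zero, let $\nu$ be the corresponding probability measure. By Proposition \ref{prop:B} and Lemma \ref{lem:lax} (ii), $\nu$ is invariant under \eqref{NLS}. It is translation invariant, and $\E_\nu\int|u|^4<\infty$ by Proposition \ref{prop:B} with coupling $2\beta$. Applying \eqref{L4} to $\sqrt\beta u$ gives
\begin{equation}\label{L4b}
\beta\,\E_\nu|u(0)|^4+\frac{16}{\pi\beta}\int_0^\kappa\!\!\int_\R\E_\nu\,\omega_{\sqrt\beta u}\,d\xi\,d\eta\le\E_\nu\big[2\beta m^2+8\kappa^2m\big].
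\end{equation}
By the definition of relative entropy,
\begin{equation}\label{logZ}
\log Z_L(\mathcal I)=\beta L\,\E_\nu|u(0)|^4-\Ent(\nu|\mu_L).
\end{equation}
Put $m_0=\sup_{L\ge1}L^{-1}\sum_k(\alpha+k^2)^{-1}<\infty$ and $b_0=\max(10^6\kappa^2/\beta,\,8m_0)$. The second bound below is what makes the mass cutoff unnecessary. Under the spectral cutoff, a large mass density can only be carried by high frequencies.

\begin{lemma}\label{lem:shell}
For all $L\ge1$,
\begin{align*}
\log Z_L([0,b])&\le(2\beta b^2+8\kappa^2b)L&&\text{for }b>0,\\
\log Z_L((b,2b])&\le-\beta b^2L&&\text{for }b\ge b_0 .
\end{align*}
\end{lemma}

\begin{proof}
The first bound follows from \eqref{L4b}, \eqref{logZ} and $\Ent\ge0$. For the second, let $\mathcal I=(b,2b]$ and $K=\beta b/(36\kappa)$, so that $\kappa/K\le36\cdot10^{-6}$. By \eqref{L4b}, $\E_\nu|u(0)|^4\le9b^2$. Lemma \ref{lem:floquet} (iii), applied to $\sqrt\beta u$, gives
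\[
\E_\nu\fint|P_{\le K}u|^2\le\frac{9K\kappa}\beta+18b\Big(\frac\kappa K\Big)^{1/2}\le\frac b2 .
\]
Hence $F=\frac12K^2\int_{L\T}|P_{>K}u|^2$ satisfies $\E_\nu F\ge\frac14K^2bL$. On the other hand,
\[
\log\E_{\mu_L}e^F=-\sum_{|k|>K}\log\Big(1-\frac{K^2}{2(\alpha+k^2)}\Big)\le K^2m_0L\le\tfrac18K^2bL .
\]
So $\Ent(\nu|\mu_L)\ge\frac18K^2bL\ge10\beta b^2L$, and \eqref{logZ} gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} \textup{(i)} and \textup{(ii)}]
Summing Lemma \ref{lem:shell} over dyadic intervals gives $Z_L\le e^{CL}$. Let $a=\min(\kappa/\sqrt\beta,\sqrt\NN)$. By Lemma \ref{lem:floquet}, both constraints in \eqref{Gibbs} hold when $\|u\|_{L^\infty}\le a$. So $Z_L>0$, and Lemma \ref{lem:gauss} (ii) gives
\begin{equation}\label{Zlow}
\liminf_{L\to\infty}L^{-1}\log Z_L\ge-\epsilon(a).
\end{equation}
Let $b_*=\max\big(b_0,\sqrt{(1+\epsilon(a))/\beta}\big)$. For large $L$ and all $j\ge0$, we get
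\[
\rho_L(2^jb_*<m\le2^{j+1}b_*)\le\exp(-4^jL/2).
\]
Therefore
\begin{equation}\label{mtail}
\lim_{L\to\infty}\E_{\rho_L}\big[m^2\1_{\{m>b_*\}}\big]=0 .
\end{equation}
By monotone convergence, \eqref{L4b} holds for $\nu=\rho_L$ also when $\NN=\infty$. Consequently, for large $L$,
\begin{equation}\label{SL}
\begin{gathered}
\E_{\rho_L}|u(0)|^4\le C,\\
S_L:=L^{-1}\Ent(\rho_L|\mu_L)=\beta\,\E_{\rho_L}|u(0)|^4-L^{-1}\log Z_L\le C .
\end{gathered}
\end{equation}
Lemma \ref{lem:loc} and Lemma \ref{lem:gauss} (i) now give
\begin{equation}\label{holder}
\E_{\rho_L}\|u\|_{C^{1/4}([0,1])}^2\le C_\alpha(1+S_L).
\end{equation}
With translation invariance, this proves tightness.

A limit point $\rho$ inherits the symmetries and the fourth moment bound. Passing to the limit in Lemma \ref{lem:loc} for bounded continuous $F$, and then taking the supremum over $F$, we obtain
\begin{equation}\label{entlim}
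\Ent\big(\rho|_I\,\big|\,\mu_{OU}|_I\big)\le(|I|+C_\alpha)\limsup_{L\to\infty}S_L .
\end{equation}
This proves (ii).
\end{proof}

\section{Dynamics on the line}\label{s:dyn}

\subsection{Uniqueness}\label{ss:uniq}

\begin{proof}[Proof of Theorem \ref{thm:uniq}]
Fix $T$, and choose $K\ge1$ such that $N_T(x)\le K(1+|x|)$ for both solutions. We show that they agree for $|t|\le\tau=\min(T,c/K)$, with $c$ an absolute constant. The theorem then follows by iteration.

Let $u$ be either solution. Take $z\in\Gamma$ large, and set $\delta=1/(32K)$ and $X=\delta\eta$. For $|t|\le T$, Lemma \ref{lem:ric} applies to $u(t)\1_{[-X,X]}$ with $N=\eta/16$. It gives a function $r(t,x)$ and a solution $\phi(t,x)$ of \eqref{ZS} on $[-X,X]$. By \eqref{rbound} and Young's inequality,
\[
\int_{-X}^X|ur|\le\eta^{-1}\int_{-X}^X|u|^2\le X .
\]
The system \eqref{ZS}, \eqref{time} is invariant under
\begin{equation}\label{sym}
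u(t,x)\mapsto\bar u(-t,-x),\qquad(\psi_1,\psi_2)(t,x)\mapsto(\psi_2,\psi_1)(-t,-x).
\end{equation}
This provides a second solution $\tilde\phi$ of \eqref{ZS}. We have $\phi_1=\tilde\phi_2=1$ at $x=0$, and for $|x|\le X$,
\begin{equation}\label{cones}
\begin{aligned}
|\phi_2|&\le\tfrac12|\phi_1|,&\big|\log|\phi_1|-\eta x\big|&\le X,\\
|\tilde\phi_1|&\le\tfrac12|\tilde\phi_2|,&\big|\log|\tilde\phi_2|+\eta x\big|&\le X .
\end{aligned}
\end{equation}

Consider the Lax solution $\psi=\Psi(t,x)\phi(0,0)$. On $[-X,X]$ we can write $\psi=a(t)\phi+b(t)\tilde\phi$, with $a(0)=1$ and $b(0)=0$. By \eqref{cones}, $|\psi|$ is comparable to $|a||\phi|+|b||\tilde\phi|$. We apply Lemma \ref{lem:lax} (i) at $x=-X$ and at $x=0$, where $1+|z|+N_T(x)\les\eta$. With an absolute constant $C_1$, this gives
\[
|b(t)|\les e^{C_1|t|\eta^2-2\eta X+2X}\le e^{(C_1|t|-\delta)\eta^2},\qquad|a(t)|+|b(t)|\gtrsim e^{-C_1|t|\eta^2}.
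\]
Choose $c$ so that $C_1\tau\le\delta/4$. Then $|b/a|\les e^{-\delta\eta^2/2}$ for $|t|\le\tau$.

Fix a bounded interval $I\ni0$. For large $z\in\Gamma$, we conclude that on $[-\tau,\tau]\times I$ the component $\psi_1$ does not vanish, and $\varrho=\psi_2/\psi_1=r+O(e^{-\delta\eta^2/4})$. Since $u$ is tempered and $G_z$ decays exponentially, \eqref{ric} and \eqref{rbound} give
\[
\|\varrho(t)\|_{L^\infty(I)}\les\eta^{-1/2},\qquad\|\varrho(t)\|_{L^2(I)}\les\eta^{-1},\qquad2iz\varrho(t)\to\bar u(t)\ \text{ in }L^2(I).
\]
The bounds are uniform in $t$, and the limit holds for each $t$ as $z\to\infty$ in $\Gamma$.

Let $\theta=\log\psi_1+izx+2iz^2t$, with $\theta(0,0)=0$. Then $\theta_x=u\varrho\to0$ in $L^\infty_tL^1(I)$. For $\chi\in C_c^\infty(I)$, \eqref{dtlog1} reads
\[
\frac d{dt}\int\chi\theta\,dx=\int-i\chi'u\varrho+\chi\big(2iu(\bar u-2iz\varrho)+iu^2\varrho^2\big)\,dx .
\]
The right-hand side is bounded and tends to $0$ for each $t$. So $\theta\to0$ uniformly, which means that $e^{i(zx+2z^2t)}\psi\to(1,0)$. Combining this with its image under \eqref{sym}, we obtain for all $x$ and all $|t|\le\tau$
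\[
\Psi(t,x;z)\,F(z)\,e^{i(zx+2z^2t)\sigma_3}\to I\qquad\text{as }z\to\infty\text{ in }\Gamma .
\]
Here $F(z)$ is the matrix with columns $\phi(0,0)$ and $\tilde\phi(0,0)$. It is the same for the two solutions.

Let $\Psi^{(1)}$ and $\Psi^{(2)}$ correspond to the two solutions, and let $R(z)=\Psi^{(1)}(\Psi^{(2)})^{-1}$ at a fixed $(t,x)$. Then $R\to I$ at infinity in $\Gamma$. The same holds in the complex conjugate sector, because $R(\bar z)^*=R(z)^{-1}$. By Lemma \ref{lem:lax}, $R$ is entire and $\|R(z)\|\les e^{C|z|^2}$. The two remaining sectors have opening $\pi/3<\pi/2$, so $R$ is bounded by the Phragm\'en-Lindel\"of principle. Hence $R=I$. Thus $\Psi^{(1)}=\Psi^{(2)}$ for $|t|\le\tau$, and \eqref{ZS} shows that the two solutions agree.
\end{proof}

\subsection{Existence and invariance}

Let $\mathbf P_L$ be the law of the periodic solution with initial law $\rho_L$, viewed as a measure on the Polish space
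\[
\mathcal X=C(\R;H^{-2}_\loc(\R))\cap L^3_\loc(\R^2).
\]
Convergence in law in Theorem \ref{thm:main} (iii) refers to this space. In this subsection $L$ is large.

\begin{lemma}\label{lem:mass}
For $T\ge1$ and $y\in\R$ we have $\E_{\mathbf P_L}N_T(y)\le CT$, uniformly in $L$.
\end{lemma}

\begin{proof}
We may take $y=0$. Fix $0\le\chi\in C_c^\infty((-1,2))$ with $\chi=1$ on $[0,1]$. A subscript $\eps$ now denotes convolution in $x$ with a non-negative mollifier supported in $[-\eps,\eps]$, $\eps\le1$. Let
\begin{equation}\label{current}
j_\eps(u)=\Im\int\chi'\,\bar u_\eps\,\partial_xu_\eps\,dx .
\end{equation}
By Lemma \ref{lem:loc}, Lemma \ref{lem:gauss} (iii) and \eqref{SL}, we have $\E_{\rho_L}|j_\eps|\le C$. The equation gives
\[
\frac d{dt}\int\chi|u_\eps|^2=2j_\eps(u)-4\beta\Im\int\chi\,\bar u_\eps\,(|u|^2u)_\eps .
\]
Since $u\in L^4_\loc(\R^2)$, the last term tends to $0$ in $L^1([-T,T])$. Therefore
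\[
N_T(0)\le\int\chi|u(0,x)|^2dx+2\liminf_{\eps\to0}\int_{-T}^T|j_\eps(u(t))|\,dt .
\]
We conclude by Fatou's lemma and the invariance of $\rho_L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} \textup{(iii)}]
By Lemma \ref{lem:mass}, \eqref{SL}, \eqref{holder} and the invariance of $\rho_L$, the norms of $u$ in $L^\infty_tL^2_x$, $L^4_{t,x}$ and $L^2_tC^{1/4}_x$ on any rectangle are tight under $\mathbf P_L$. Through the equation, they control $u_t$ in $L^{4/3}_tH^{-2}_x$. Such bounds give compactness in $C(\R;H^{-2}_\loc)$ by the Arzel\`a-Ascoli theorem, in $L^2_\loc(\R^2)$ by the Aubin-Lions lemma, and in $L^3_\loc(\R^2)$ by interpolation. So the $\mathbf P_L$ are tight on $\mathcal X$.

Let $\mathbf P$ be a limit point along a sequence with $\rho_L\to\rho$. Distributional solutions form a closed subset of $\mathcal X$, so $\mathbf P$ is carried by them. It is invariant under translations in $x$, and $u(t)$ has law $\rho$ for each $t$. The functions $N_T(y)$ are lower semicontinuous on $\mathcal X$. Hence the variables $N_T(y)$, $y\in\Z$, are integrable and identically distributed, and
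\[
\sum_{y\in\Z}\mathbf P\big(N_T(y)>|y|\big)<\infty .
\]
Continuity in $H^{-2}_\loc$ and local boundedness in $L^2_\loc$ imply weak continuity in $L^2_\loc$. By the Borel-Cantelli lemma, $\mathbf P$ is therefore carried by the set $\mathcal S$ of tempered solutions, which is Borel in $\mathcal X$.

By Theorem \ref{thm:uniq}, the continuous map $u\mapsto u|_{t=0}$ is injective on $\mathcal S$. By the Lusin-Souslin theorem, its image $\Sigma$ is Borel and so is its inverse. Thus $\rho(\Sigma)=1$, and $\mathbf P$ is the image of $\rho$ under this inverse. In particular $\mathbf P$ is determined by $\rho$, so $\mathbf P_L$ converges along the whole sequence. The set $\mathcal S$ is invariant under time translations, so the solution maps form a group acting on $\Sigma$. They preserve $\rho$, because $u(t)$ has law $\rho$ under $\mathbf P$.
\end{proof}

\subsection{The limit is interacting}

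\begin{proof}[Proof of Theorem \ref{thm:main} \textup{(iv)}]
Let $F(u)=\ph(\int uf_1,\int uf_2)$, with $\ph\in C_c^\infty(\C^2)$ and $f_1,f_2\in C_c^\infty(\R)$. If a random weak solution with coupling $\beta'$ has law $\rho$ at all times, then
\begin{equation}\label{gen}
\E_\rho\,F'(u)\big[iu_{xx}+2i\beta'|u|^2u\big]=0\qquad\text{for all such }F .
\end{equation}
By (iii), this holds for $\beta'=\beta$. Under a translation- and phase-invariant Gaussian measure, the law of $(\int u\,e^{it\partial_x^2}f_j)_{j=1,2}$ does not depend on $t$. So if $\rho$ were a mixture of such measures, \eqref{gen} would hold with $\beta'=0$. By (ii), this includes the case that $\rho$ is Gaussian. It remains to rule out \eqref{gen} for $\beta'\ne\beta$.

Subtracting the two identities gives $\E_\rho F'(u)[i|u|^2u]=0$. Fix $x\ne0$, and let $f_1$ and $f_2$ approximate $\delta_0$ and $\delta_x$. The limit is justified by the continuity of the paths and the fourth moment bound. We find that the law of $(u(0),u(x))$ is infinitesimally invariant under the flow
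\[
(a_1,a_2)\mapsto\big(e^{it|a_1|^2}a_1,\,e^{it|a_2|^2}a_2\big).
\]
This flow preserves $C_c^\infty(\C^2)$, so the law is invariant under it. Thus for all $t$,
\[
\E_\rho\,u(x)\bar u(0)=\E_\rho\,e^{it(|u(x)|^2-|u(0)|^2)}u(x)\bar u(0).
\]
By (ii), $|u(x)|\ne|u(0)|$ almost surely. Averaging over $t\in[0,T]$ with $T\to\infty$, we get $\E_\rho\,u(x)\bar u(0)=0$. Letting $x\to0$ gives $u(0)=0$ almost surely, which contradicts (ii).
\end{proof}

\section{The weakly nonlinear case}\label{s:weak}

Here $\NN=\infty$ and $\E$ denotes expectation under $\rho_L$. For small $\beta$, the constant in \eqref{mtail} is $b_*=10^6\kappa^2/\beta$. If $m\le b_*$ and $B\ge0$, then $m^2\le Bm+b_*(m-B)_+$. So \eqref{mtail} and Jensen's inequality give
\begin{equation}\label{m2}
2\beta\,\E m^2\le2\beta B\,\E m+C\kappa^2\,\E(|u(0)|^2-B)_++o(1)
\end{equation}
as $L\to\infty$, uniformly in $B$, with an absolute constant $C$.

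\begin{proof}[Proof of Theorem \ref{thm:weak} \textup{(i)}]
Let $\bar S=\limsup_{\beta\to0}\limsup_{L\to\infty}S_L$. By \eqref{entlim} and Pinsker's inequality, it suffices to show that $\bar S=0$. Take a sequence of pairs $(\beta,L)$ with $\beta\to0$ and $S_L\to\bar S$. Since $\epsilon(\kappa/\sqrt\beta)\to0$ in \eqref{Zlow}, we can let $L\to\infty$ so fast that $L^{-1}\log Z_L\ge-o(1)$ and the error in \eqref{m2} tends to $0$. All limits below are along this sequence. By \eqref{SL} and \eqref{L4b},
\begin{equation}\label{Sbound}
S_L\le2\beta\,\E m^2+8\kappa^2\,\E m-\frac{16}{\pi\beta}\int_0^\kappa\!\!\int_\R\E\,\omega\,d\xi\,d\eta+o(1),\qquad\omega=\omega_{\sqrt\beta u}.
\end{equation}

Using \eqref{m2} with $B=0$ and \eqref{holder}, we get $S_L\le C_\alpha\kappa^2(1+S_L)+o(1)$. So $\bar S<\infty$ if $\kappa$ is small. By \eqref{holder} we may assume that $u$ converges in law to a stationary process $u_*$, and that $\E m$ converges. Set $m_*=\E|u_*(0)|^2$, and let
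\[
\delta=\lim\E m-m_*=\lim_{B\to\infty}\lim\E(|u(0)|^2-B)_+
\]
be the mass that escapes to large amplitudes. Lemma \ref{lem:loc} with $F=c(|u(0)|^2-B)_+$, Lemma \ref{lem:gauss} (i) and \eqref{m2} give
\begin{equation}\label{defect}
\delta\le C_\alpha\bar S,\qquad\limsup2\beta\,\E m^2\le C\kappa^2\delta .
\end{equation}

We now show that the integral in \eqref{Sbound} cancels $8\kappa^2m_*$. Fix $z$ with $\eta>0$, and take a Floquet solution for the potential $q=\sqrt\beta u$ with $|\lambda|\ge1$. By \eqref{bloch},
\[
s+G_z*\bar q=G_z*\big[(1-n)(\bar q+2\eta s)\big].
\]
By \eqref{floq}, $\fint|s|^2\le\omega/(4\eta^2)$ and $\fint(1-n)^2\le2d/\eta\le2\omega/\eta^2$. The function $\min(|\cdot|,B)^2$ is $2B$-Lipschitz, so
\[
\fint\min(|G_z*\bar u|,B)^2\le\frac\omega{4\eta^2\beta}+C_\eta B\,\omega^{1/2}\Big(m+\frac\omega\beta\Big)^{1/2}.
\]
Along any subsequence with $\E\,\omega=O(\beta)$, the expectation of the last term tends to $0$. The expectation of the left-hand side converges, because the tails of the convolution are uniformly small in mean. Letting $B\to\infty$, we obtain
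\[
\liminf\beta^{-1}\E\,\omega(z)\ge4\eta^2\,\E|G_z*\bar u_*(0)|^2 .
\]
By Plancherel's theorem, the integral of the right-hand side in $\xi$ is $\pi\eta m_*$. By Fatou's lemma, the lower limit of the term subtracted in \eqref{Sbound} is therefore at least $8\kappa^2m_*$. Together with \eqref{defect}, this gives $\bar S\le C\kappa^2\delta\le C_\alpha\kappa^2\bar S$. Hence $\bar S=0$ for small $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weak} \textup{(ii)}]
Fix $a\in(\sqrt\alpha,\kappa)$ and consider the event $\|u-a\beta^{-1/2}\|_{L^\infty}\le1$. For small $\beta$ it implies $h(\sqrt\beta u)\le\kappa$, by Lemma \ref{lem:floquet}. By the Cameron-Martin formula and symmetry, its $\mu_L$-probability is at least $e^{-\alpha a^2L/\beta}\mu_L(\|u\|_{L^\infty}\le1)$. So for small $\beta$,
\[
\liminf_{L\to\infty}\frac{\log Z_L}L\ge\frac{(a-\sqrt\beta)^4-\alpha a^2}\beta-\epsilon(1)\ge\frac c\beta .
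\]
On the other hand, \eqref{SL}, \eqref{L4b} and \eqref{m2} give
\[
L^{-1}\log Z_L\le\beta\,\E|u(0)|^4\le C\kappa^2\,\E m+o(1),
\]
and $\E m\le b_*+o(1)$. The fourth moment bound lets us pass to the limit in the second moment. Hence $\beta\,\E_{\rho^\beta}|u(0)|^2\ge c$ and $\beta^2\,\E_{\rho^\beta}|u(0)|^4\le C$, with constants independent of $\beta$. The Paley-Zygmund inequality concludes the proof.
\end{proof}

\appendix

\section{The Bou\'e-Dupuis formula and local entropy}\label{a:BD}

The Cameron-Martin norm of $\mu_L$ is $\|f\|_{\mathbb H}^2=2\int(|f_x|^2+\alpha|f|^2)$. Let $(X_t)_{t\in[0,1]}$ be the associated Brownian motion, so that $X_1$ has law $\mu_L$. The Bou\'e-Dupuis formula \cite{BD,Zh}, in the form given in \cite[Proposition A.1]{TW}, states that for bounded Borel $F$,
\[
\log\E_{\mu_L}e^F=\sup_\theta\E\Big[F\Big(X_1+\int_0^1\theta_t\,dt\Big)-\frac12\int_0^1\|\theta_t\|_{\mathbb H}^2\,dt\Big].
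\]
The supremum is over progressively measurable $\theta$ with $\E\int_0^1\|\theta_t\|_{\mathbb H}^2dt<\infty$. The next proof follows Lehec's approach \cite{Le} to inequalities of Brascamp-Lieb type.

\begin{lemma}\label{lem:loc}
Let $\nu$ be a translation-invariant probability measure on $C(L\T)$, and let $I$ be an interval with $|I|+2\le L$. If $F$ is Borel, bounded below and depends only on $u|_I$, then
\[
\E_\nu F\le(|I|+C_\alpha)\frac{\Ent(\nu|\mu_L)}L+\log\E_{\mu_L}e^F .
\]
\end{lemma}

\begin{proof}
We may assume that $F$ is bounded. Take a smooth $0\le\chi\le1$, equal to $1$ on $I$, supported within distance $1$ of $I$, with $|\chi'|\le2$. Let $\chi_y=\chi(\cdot-y)$ and $F_y(u)=F(u(\cdot+y))$. Since $\int\chi\chi'=0$,
\[
\int_0^L\|\chi_yf\|_{\mathbb H}^2\,dy=\|\chi\|_{L^2}^2\|f\|_{\mathbb H}^2+2\|\chi'\|_{L^2}^2\|f\|_{L^2}^2\le p\|f\|_{\mathbb H}^2,\qquad p=|I|+C_\alpha .
\]
Replacing a drift $\theta$ by $\chi_y\theta$ does not change the value of $F_y$. Hence
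\[
\E F_y\Big(X_1+\int_0^1\theta_t\,dt\Big)\le\log\E_{\mu_L}e^F+\frac12\E\int_0^1\|\chi_y\theta_t\|_{\mathbb H}^2\,dt .
\]
Integrate in $y$, divide by $p$ and take the supremum over $\theta$. For $\tilde F=p^{-1}\int_0^LF_y\,dy$, this gives $\log\E_{\mu_L}e^{\tilde F}\le\frac Lp\log\E_{\mu_L}e^F$. The lemma follows from $\frac Lp\E_\nu F=\E_\nu\tilde F\le\Ent(\nu|\mu_L)+\log\E_{\mu_L}e^{\tilde F}$.
\end{proof}

\section{Gaussian estimates}\label{a:G}

The weak convergence $\mu_L\to\mu_{OU}$ on $C(\R)$ is proved in \cite[Appendix B]{TW}. For $a>0$ let $\epsilon(a)=-\log\mu_{OU}(\sup_{[0,1]}|u|<a)$. This is finite, and tends to $0$ as $a\to\infty$.

\begin{lemma}\label{lem:gauss}
There is $c>0$, independent of $L\ge8$ and $\eps\le1$, such that
\begin{itemize}
\item[(i)] $\E_{\mu_L}\exp\big(c\|u\|_{C^{1/4}([0,1])}^2\big)\le2$;
\item[(ii)] $\liminf_{L\to\infty}L^{-1}\log\mu_L(\|u\|_{L^\infty}\le a)\ge-\epsilon(a)$;
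\item[(iii)] $\E_{\mu_L}\exp(c|j_\eps|)\le2$, where $j_\eps$ is defined in \eqref{current}.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Uniformly in $L$ we have $\E|u(0)|^2\le m_0$ and $\E|u(x)-u(y)|^2\les|x-y|$. The claim follows from the theorems of Kolmogorov and Fernique.

(ii) By the Gaussian correlation inequality \cite{Ro}, the probability of an intersection of symmetric convex sets is at least the product of their probabilities. So $\mu_L(\|u\|_{L^\infty}\le a)\ge\mu_L(\sup_{[0,1]}|u|<a)^{\lceil L\rceil}$. Now use $\mu_L\to\mu_{OU}$.

(iii) We can write $j_\eps=\sum_{k,l}a_{kl}g_k\bar g_l$ with a Hermitian matrix satisfying
\[
|a_{kl}|\le\frac{|k+l|\,|\widehat{\chi'}(k-l)|}{2L\sqrt{(\alpha+k^2)(\alpha+l^2)}} .
\]
The diagonal vanishes because $\int\chi'=0$. Using $(k+l)^2\le2k^2+2l^2$ and Parseval's identity, we get $\E j_\eps^2=\sum|a_{kl}|^2\le m_0\|\chi'\|_{L^2}^2$. Hypercontractivity for polynomials of degree two gives the exponential moment.
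\end{proof}

\end{document}
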